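# Symplectic 4-manifolds as pseudoholomorphic branched coverings of $\mathbf{CP}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed integral symplectic 4-manifold has a finite pseudoholomorphic map onto $\mathbf{CP}^2$, for suitable tame almost complex structures, whose branch curve is a $J$-curve with ordinary nodes and cusps. Thus negative nodes can be removed from the coverings of Auroux and Katzarkov. They can also be removed from one-parameter families, so that in high degree the equisingular isotopy class of the branch curve is a symplectic invariant. For a projective surface, it is the class of the branch curve of a generic projection.

AMS 53D35, 57R17, 32Q65, 14H50

## Introduction

Let $(X,\omega)$ be a closed connected symplectic 4-manifold, and $L$ a complex line bundle whose real Chern class is $[\omega/2\pi]$. Any symplectic form admits such an $L$ after a small perturbation and a rescaling. We denote by $J_0$ and $\omega_0$ the standard structures on $\mathbf{CP}^2$, lines having area $2\pi$. An almost complex structure on $\mathbf{CP}^2$ is *tame* if $\omega_0$ is positive on its complex lines.

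Using the method of Donaldson [D], Auroux [Au1] proved that three suitable sections of $L^k$, with $k$ large, present $X$ as a branched covering of $\mathbf{CP}^2$. The branch curve is a symplectic surface with cusps and transverse double points. These double points may be *negative*, and then the curve is not holomorphic for any tame $J$. Likewise, the invariants which Auroux and Katzarkov [AK] extract from the curve are defined only up to creation and cancellation of pairs of opposite nodes.

Sikorav [S] extended projective duality and the Plücker formulas to $J$-curves, and pointed to the negative nodes as the obstacle to applying this theory to all symplectic 4-manifolds. Auroux, Donaldson, Katzarkov and Yotov [ADKY, §2] expected that they can be cancelled; see also [Au4]. To our knowledge the question has remained open. We answer it here.

**Theorem 1.** *For every large $k$ there exist a tame structure $J$ on $\mathbf{CP}^2$, a structure $J_X$ on $X$ tamed by $\omega$, and a $(J_X,J)$-holomorphic map $f:X\to\mathbf{CP}^2$ with $f^*\mathcal O(1)\simeq L^k$, such that:*

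*(i) $J$ is integrable near the set $D_k$ of critical values, and at each critical point $f$ is $(x,y^2)$ or $(x,y^3-xy)$ in holomorphic coordinates;*

*(ii) $D_k$ is a $J$-curve whose only singularities are ordinary nodes and cusps, and the critical set of $f$ is its normalization.*

By a *positive cuspidal curve* we mean the image of a closed oriented surface under a smooth map to $\mathbf{CP}^2$ of the following kind. The map is a symplectic immersion except at finitely many points, near which it parametrizes ordinary $J_0$-holomorphic cusps. It is injective except for positive transverse double points. An *isotopy* is a smooth family of such maps; it extends to an ambient isotopy. The curve $D_k$ will be of this kind. We denote by $\theta_k$ the monodromy of $f$ over $\mathbf{CP}^2\setminus D_k$.

**Theorem 2.** *For large $k$, the isotopy class of the pair $(D_k,\theta_k)$ given by our construction depends only on $(X,\omega,L)$. If $X$ is a projective surface, $L$ is ample and $\omega$ is Kähler, it is the class defined by a generic projection of $X$ embedded by $|L^k|$.*

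As in [Au1], uniqueness is asymptotic: two sequences of choices give isotopic pairs from some value of $k$ on. The choices are listed in 5.A. Theorem 2 is not a formal consequence of Theorem 1, since Kulikov [K2, Theorem 7.7] has shown that negative nodes cannot always be avoided in an isotopy between two coverings which have none.

It follows that $\pi_1(\mathbf{CP}^2\setminus D_k)$ and the braid monodromy of $D_k$ are symplectic invariants, without any stabilization.

Here is the idea of the proof. At Donaldson's scale, the ramification curve consists of about $k^2$ pieces of unit size, whose images are holomorphic up to an error $\varepsilon=k^{-1/2}$. Call a point bad if another branch passes within distance $\delta$ of its image, at an angle less than $\eta$. For random sections the bad points should have density $\rho\approx k^2\delta^2\eta^2$. We make the curve exactly holomorphic on the bad set by solving a $\bar\partial$-equation. This turns the tangents by about $\varepsilon$, but it moves the points only by $\varepsilon\rho$. If $\eta$ is slightly larger than $\varepsilon$ and $\delta$ is somewhat smaller, then $\varepsilon\rho\ll\delta$. Hence no nearly tangent intersection appears outside the bad set, and all nodes are positive.

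Section 1 recalls what we need from Donaldson and Auroux. The new arguments are in section 2, where we estimate the bad set, and in section 3, where we correct the curve. In section 4 we rebuild the covering and prove Theorem 1. Theorem 2 is proved in section 5, and section 6 gives some consequences.

## 1. Asymptotically holomorphic maps to $\mathbf{CP}^2$

**1.A. Conventions; peak sections.** Equip $L$ with a Hermitian connection of curvature $-i\omega$. An *atlas* consists of an $\omega$-compatible almost complex structure $I$ and of the following objects, depending smoothly on $x\in X$:

- a chart $z_x$ near $x$, with values in $(T_xX,I)$, such that $z_x(x)=0$ and $dz_x(x)=\mathrm{Id}$;
- a local section $\sigma_x$ of $L\otimes L_x^{-1}$ such that $\sigma_x(x)=1$ and $\nabla\sigma_x=\big(-\frac12\sum\bar z_jdz_j+O(|z|^2)\big)\sigma_x$, where $z_1,z_2$ are unitary components of $z_x$.

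For fixed $I$, the atlases form a nonempty convex set. In the Kähler case one can take $z_x$ and $\sigma_x$ holomorphic. We view $\sigma_x$ as a section of $L$ by choosing a unit vector in $L_x$.

From now on $k$ is large, $\varepsilon=k^{-1/2}$, and *lengths and norms on $X$ refer to the metric $k\,\omega(\cdot,I\cdot)$*. The symbols $O$, $o$ and the constants $c>0$ are uniform in $k$, in the point, and in the parameters $t,w$ introduced below. We write $O_\infty(a)$ for a quantity whose $C^m$ norm is $O(a)$ for each $m$. We fix a cut-off function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

A sequence $s$ of sections of $L^k$ or $\mathbf C^3\otimes L^k$ is *asymptotically holomorphic* if $s=O_\infty(1)$ and $\bar\partial s=O_\infty(\varepsilon)$. Put $\zeta=\sqrt k\,z_x$. For a fixed polynomial $P$, the *peak section*
$$\chi(|\zeta|/\log k)\,P(\zeta)\,\sigma_x^k$$
is asymptotically holomorphic, with bounds decaying like $e^{-|\zeta|^2/5}$ [D]. Our cut-off radius is smaller than the usual one, but the error it causes is still $O(k^{-\infty})$.

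**1.B. Generic sequences.** We use the language of limits, as in [Mo]. Let $s$ be an asymptotically holomorphic sequence of sections of $\mathbf C^3\otimes L^k$. For any points $x_k$, the functions $s/\sigma_{x_k}^k$ of $\zeta$ subconverge in $C^\infty_{loc}$ to a holomorphic map $\mathbf C^2\to\mathbf C^3$.

We call $s$ *generic* if every such limit has no zero and defines a map $\mathbf C^2\to\mathbf{CP}^2$ whose only singularities are folds and cusps, that is, the two models of Theorem 1. For a family $s_t$, $t\in[0,1]$, we also take limits along arbitrary sequences $t_k$. By compactness, genericity is equivalent to the uniform transversality conditions (1), (2), (3), (4) of [Au2, Definition 3.2].

**Theorem** (Auroux). *Generic sequences exist for every $I$. Two generic sequences, relative to $I_0$ and $I_1$, are joined for large $k$ by a generic family $s_t$ relative to a path $I_t$.*

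See [Au1], and [Au2, Theorem 3.1], [Au3] for the version with bounds on all derivatives. By approximation we may take families to be smooth in $t$.

Let $s$ be generic and $f=[s]$. Let $E$ be the 6-manifold of complex lines in $T\mathbf{CP}^2$. The following properties are read off from the limits.

(G1) The set $R=\{\det\partial f=0\}$ is a smooth surface of bounded geometry, with a tubular neighbourhood of uniform radius. We have $|\partial f|\ge c$ and $|\det\partial f|\ge c\min(1,\mathrm{dist}(\cdot,R))$. Since $\det\partial f$ is asymptotically holomorphic, $TR$ is complex up to $O_\infty(\varepsilon)$.

(G2) The Gauss map $\gamma:R\to E$, $\gamma(p)=\mathrm{Im}\,\partial f_p$, has bounded derivatives and is uniformly bi-Lipschitz on discs of a uniform radius. Indeed the Gauss map of an ordinary cusp is an immersion.

(G3) Call *cusps* of $s$ the points of $R$ where $\partial f$ vanishes on $\ker\partial(\det\partial f)$. They converge to the cusps of the limits, are uniformly separated, and move smoothly in families. At a fixed distance from them, $f|_R$ is uniformly an immersion.

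**1.C. Straightening at the cusps.** This step follows [Au1, §4.1]. Fix a sufficiently small constant $r>0$. Near a cusp $q$ of $s$, write any section as $h\sigma_q^k$. Let $\Pi h$ be the $L^2$-projection of $h$ on the holomorphic functions in the ball $|\zeta|<5r$. Define a linear operator $H$ by replacing $h$, near each cusp, by
$$h+\chi(|\zeta|/2r)(\Pi h-h).$$
By the $L^2$ estimate for $\bar\partial$ in the ball and interior regularity, $H$ changes an asymptotically holomorphic sequence by $O_\infty(\varepsilon)$.

With the same cut-off, we change $I$ and the connection of $L^k$ by $O_\infty(\varepsilon)$, so that $\zeta$ and $\sigma_q^k$ become holomorphic on $|\zeta|\le2r$. The operators $\nabla,\partial,\bar\partial$ will refer to these modified structures.

**1.D. Random perturbations.** We set
$$\kappa=k^{1/10^6},\qquad \eta=\varepsilon\kappa,\qquad \delta=\varepsilon\kappa^{-22},\qquad \rho=\kappa^{-23}.$$
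Note that $\eta^2\ll\delta\ll\varepsilon\ll\eta\ll\rho^3$.

Choose finitely many *centres* $x_i\in X$ with weights $\mu_i\in[0,1]$. We require that each unit ball contains $O(1)$ centres, and that each point is at distance $O(1)$ from a centre of weight $\ge c$. The weights will only serve to pass from one system of centres to another.

Let $e_{i,a}$ be $\mu_i$ times the peak section at $x_i$ with polynomial $\zeta^a$, $|a|\le40$. Put
$$s^w=H\Big(s+\sum w_{i,a}\,e_{i,a}\Big),$$
where the $w_{i,a}$ are independent and uniformly distributed in the ball of radius $1/\kappa$ of $\mathbf C^3$.

The sections $s^w$ are asymptotically holomorphic and $s^w-s=O_\infty(1/\kappa)$. So they have the same limits as $s$, and satisfy (G1)–(G3) uniformly in $w$. Their cusps are within $o(1)$ of those of $s$. In particular, *$s^w$ is holomorphic on the ball of radius $3r/2$ around each of its cusps*.

Until the end of section 4 we write $s$ for $s^w$, and $f,R,\gamma$ for the associated objects.

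## 2. Near tangencies are sparse

**2.A. The bad set.** We write an element of $E$ as a flag $F=(y,\ell)$, where $y\in\mathbf{CP}^2$ and $\ell$ is a unit linear form on $\mathbf C^3$ vanishing at $y$, defined up to a phase. Let $\Lambda\ge1$ be a constant. A point $x\in X$ is *$\Lambda$-tangent* to $F$ if
$$\mathrm{dist}(f(x),y)\le\Lambda\eta,\qquad|\ell s(x)|\le\Lambda\delta,\qquad|\nabla(\ell s)(x)|\le\Lambda\eta.\tag{1}$$
Two points are *$\Lambda$-partners* if their distance is at least $1/(\Lambda\kappa)$ and they are $\Lambda$-tangent to a common flag. Let $B_\Lambda$ be the compact set of points which have a $\Lambda$-partner, and let $B=B_1$.

We call $s$ *$\Lambda$-sparse* if the intersection of $B_\Lambda$ with any ball of radius $\rho$ can be covered by at most
$$M=\rho^3\eta^{-2}$$
balls of radius $\eta$. We say *sparse* for 1-sparse. Since $1/k\ll\delta$, a section at $C^1$ distance $O(1/k)$ from a 2-sparse section is sparse.

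**Proposition.** *The section $s^w$ is 2-sparse with probability $1-O(k^{-5})$.*

The proof occupies the rest of this section.

**2.B. Lemma.** *Let $x$ be $\Lambda$-tangent to $F$.*

*(i) Every point within distance $\eta$ of $x$ is $O(1)$-tangent to $F$.*

*(ii) There is $p\in R$ with $\mathrm{dist}(x,p)=O(\eta)$ and $\mathrm{dist}(F,\gamma(p))=O(\eta)$.*

*(iii) Every $\Lambda$-partner of $x$ is $O(1)$-tangent to $F$.*

**Proof.** (i) This is Taylor's formula, together with $\eta^2\le\delta$.

(ii) Let $n$ be a unit linear form of modulus 1 on unit vectors of $y$. By (1), the function $\ell s/ns$, an affine coordinate of $f$, has differential $O(\eta)$ at $x$. Hence $\det\partial f(x)=O(\eta)$, and (G1) gives $p$. The same differential is $O(\eta)$ at $p$, while $|\partial f_p|\ge c$. This gives the estimate on $\gamma(p)$.

(iii) Let $x$ and $x'$ be $\Lambda$-tangent to $F'=(y',\ell')$. By (ii) and (G2), $F$ and $F'$ are $O(\eta)$-close, so we may assume $\ell-\ell'=O(\eta)$. Only the middle inequality of (1) remains to be checked. As $f(x)$ and $f(x')$ are $O(\eta)$-close, in unit frames we have $s(x')=\lambda s(x)+O(\eta)$ with $\lambda=O(1)$. Therefore
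$$(\ell-\ell')s(x')=\lambda(\ell-\ell')s(x)+O(\eta^2)=O(\delta).\qquad\square$$

**2.C. Distribution of jets.** By the *jet* at $x$ we mean $(s(x),\partial s(x))\in\mathbf C^9$, in unitary frames. It is bounded, and it depends only on the coefficients whose centres lie within $3\log k$ of $x$.

**Lemma.** *The jet at one point has a probability density $O(\kappa^{18})$. The jets at 20 points with mutual distances $\ge\rho^3$ have a joint density $O\big((\kappa\rho^{-120})^{360}\big)$.*

**Proof.** Let $p_1,\dots,p_m$ be the points, with $m=1$ or $20$. For each $p_a$ choose a centre of weight $\ge c$ at bounded distance, with coordinate $\zeta$. For each other $p_b$ in the region $|\zeta|\le2\log k$, there is a complex affine function of $\zeta$, with coefficients $O(\rho^{-3})$, equal to $1$ at $p_a$ and to $0$ at $p_b$. Multiply the squares of these functions together, and then by an arbitrary affine function. The resulting polynomials have degree at most 39. Their peak sections have an arbitrary jet at $p_a$ and zero jet at the other points.

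Thus, if we ignore $H$, the linear map from the coefficients of the chosen centres to $\mathbf C^{9m}$ has a right inverse of norm at most $\beta$. Here $\beta=O(1)$ if $m=1$, and $\beta=O(\rho^{-120})$ if $m=20$. The operator $H$ changes this map by $O(\varepsilon)=o(1/\beta)$, so the same remains true with $H$.

Fix the other coefficients. The chosen ones form a bounded number $d$ of real variables, with density $O(\kappa^d)$ on a ball of radius $O(1/\kappa)$. The fibres of the jet map meet this ball in volume $O(\kappa^{18m-d})$. By the coarea formula the image density is $O((\kappa\beta)^{18m})$. $\square$

**2.D. Proof of the proposition.** Let $\Gamma$ be a maximal $\eta$-separated subset of $X$; it has $O(k^2\eta^{-4})$ points. By 2.B(i) there is a constant $\Lambda$ such that 2-partners, when moved to nearest points of $\Gamma$, become $\Lambda$-partners. In this proof "partner" means $\Lambda$-partner in $\Gamma$. By 2.B(ii) and (G1), for $\eta\le a\le1$,

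$$\text{a ball of radius }a\text{ contains }O(a^2\eta^{-2})\text{ points of }\Gamma\text{ which are }\Lambda\text{-tangent to some flag.}\tag{2}$$

Choose $O(k^2\rho^{-4})$ balls $b$ of radius $3\rho$ such that each ball of radius $2\rho$ lies in one of them. If $s$ is not 2-sparse, some $b$ contains more than $M$ points of $\Gamma$ which have a partner. Put $T=(\log k)^2$. Choose also $O(k^2)$ balls $b'$ of radius $3T$ such that each ball of radius $2T$ lies in one of them.

*Step 1. With probability $1-O(k^{-5})$, for all $b$ and $b'$, only $O(\rho M)$ points of $\Gamma\cap b$ have a partner in $b'$.*

If these points can be covered by ten balls of radius $\rho^2$, the bound follows from (2). Otherwise we find ten of them, $p_1,\dots,p_{10}$, at mutual distances $\ge\rho^2$, with partners $p'_a\in b'$. By 2.B(ii) and (G2), the ten corresponding flags are $c\rho^2$-separated, and so are the $p_a'$, with a smaller $c$. Since $1/\kappa\gg\rho$, the $p_a'$ are at distance $\ge\rho$ from $b$. So the 20 points are $\rho^3$-separated.

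For given $b,b'$ there are $O(T^{40}\eta^{-80})$ such configurations. Fix one, and round each flag to an $\eta$-dense subset of $E$ with $O(\eta^{-6})$ elements. Once the rounded flags are given, (1) forces four complex coordinates of each of the 20 jets to be $O(\eta)$. So the jets lie in a set of volume $O(\eta^{-60}\eta^{160})$. By 2.C, the total probability is
$$O\big(k^4\rho^{-4}\,T^{40}\,\eta^{20}\,(\kappa\rho^{-120})^{360}\big)=O\big(k^{-6}\kappa^{10^6}\big)=O(k^{-5}).$$

*Step 2. Distant partners.* Fix $b$ and let $n=10^7$. Let $Z_b$ be the number of sequences of $n$ pairs of partners $(p_a,p_a')$ such that $p_a\in b$, and the $p_a'$ are at distance $\ge T$ from $b$ and from each other.

Condition on the coefficients whose centres lie within $T/3$ of $b$. This determines $s$ on $b$. By (2) there are $O(\rho^2\eta^{-2})$ candidates for each $p_a$. For each candidate, fix a flag to which it is $\Lambda$-tangent. By 2.B(iii), $p_a'$ must be $O(1)$-tangent to this flag. This confines its jet to a set of volume $O(\delta^2\eta^6)$.

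The jets at the $p_a'$ are independent of each other and of the conditioning. Since $k^2\delta^2\eta^2\kappa^{18}=\rho/\kappa$, Lemma 2.C gives
$$\mathbf E(Z_b)=O\Big(\big(\rho^2\eta^{-2}\cdot k^2\eta^{-4}\cdot\kappa^{18}\delta^2\eta^6\big)^n\Big)=O\big((M/\kappa)^n\big).$$
By Markov's inequality, $Z_b\ge(M/2)^n$ has probability $O(\kappa^{-n})=O(k^{-10})$. So with probability $1-O(k^{-7})$ we have $Z_b<(M/2)^n$ for every $b$.

*Conclusion.* Assume the conclusions of both steps, and suppose that more than $M$ points of $\Gamma\cap b$ have a partner. Choose the pairs $(p_a,p_a')$ one after another. At each stage the forbidden positions for $p_a'$ lie in at most $n$ of the balls $b'$. By Step 1 this excludes only $O(\rho M)$ points $p_a$. Hence $Z_b\ge(M/2)^n$, a contradiction. $\square$

## 3. Correction of the branch curve

In sections 3 and 4 we use only three properties of $s$: it is generic, it is sparse, and it is holomorphic on the balls of radius $3r/2$ around its cusps.

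**3.A. A $\bar\partial$-equation on the bad set.** Give $R$ the conformal structure induced by the $I$-invariant part of the metric. The connection makes $L^k|_R$ a holomorphic line bundle. By (G1),
$$e=-\bar\partial(s|_R)=O_\infty(\varepsilon).$$
Let $\Delta(a)$ be the set of points of $R$ within distance $ar$ of a cusp, and $\Delta=\Delta(1)$. The form $e$ vanishes on $\Delta(3/2)$. At a cusp $q$ we have $\nabla(s|_R)(q)=\lambda_q\otimes s(q)$ for some complex linear form $\lambda_q$.

**Definition.** A *correction* is a smooth section $u$ of $\mathbf C^3\otimes L^k|_R$ such that

(a) $\bar\partial u=e$ near $(B\cap R)\cup\Delta$;

(b) $\nabla u(q)=\lambda_q\otimes u(q)$ at each cusp $q$;

(c) $|u|<\kappa^{-1/2}\delta$, and $|\nabla^mu|<\kappa^{-1/2}\eta^{2-m}$ for $m=1,2,3$.

In a smooth family $s_t$, the sets $(B_t\cap R_t)\cup\Delta_t$ form a compact subset of the total space, and we require (a) on a neighbourhood of it. The three conditions are convex.

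**Proposition.** *Corrections exist. For a smooth family of sparse sections, there is a smooth family of corrections.*

**Proof.** Cover $R$, with bounded multiplicity, by discs $U_i$ of uniform size carrying holomorphic coordinates and holomorphic frames of $L^k$ with uniform bounds. Take a partition of unity $\chi_i$, and functions $\chi_i'\in C_c^\infty(U_i)$ equal to $1$ on a uniform neighbourhood of $\mathrm{supp}\,\chi_i$, all with uniform bounds. We arrange that each component of $\Delta(5/4)$ meets only one $U_i$.

For a $(0,1)$-form $h$ vanishing on $\Delta(5/4)$, put
$$Ph=\sum\chi_i'\,C_i(\chi_ih).$$
Here $C_i$ is the Cauchy transform; when $U_i$ contains a cusp, we subtract its Taylor polynomial of order 1 at that cusp. Then $Ph$ has zero 1-jet at the cusps, and
$$\bar\partial Ph=h+Kh,\qquad Kh=\sum\bar\partial\chi_i'\;C_i(\chi_ih).$$
The form $Kh$ again vanishes on $\Delta(5/4)$. The kernels of $P$ and $K$ are supported at bounded distance from the diagonal. That of $P$ is $O(1/\mathrm{dist})$, and that of $K$ is $O_\infty(1)$.

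Choose $\psi:R\to[0,1]$ equal to $1$ on the $\eta$-neighbourhood of $B\cap R$, supported in its $2\eta$-neighbourhood, with $\nabla^m\psi=O(\eta^{-m})$. By sparseness, the support of $\psi$ has area $O(\rho^3)$ in every disc of radius $\rho$. Hence, for any $p$ and any disc $U$ of bounded radius,
$$\int_U\frac{\psi}{\mathrm{dist}(p,\cdot)}=O(\rho).$$
Indeed the disc of radius $\rho$ around $p$ contributes $O(\rho)$, and each dyadic annulus of radius $a\ge\rho$ contributes $O(\rho a)$. Therefore
$$P(\psi h)=O(\rho\|h\|_{C^0}),\qquad K(\psi h)=O_\infty(\rho\|h\|_{C^0}).\tag{3}$$

By (3), a Neumann series solves $h+K(\psi h)=e$, with $h=O_\infty(\varepsilon)$ vanishing on $\Delta(5/4)$. Put $u=P(\psi h)$. Then $\bar\partial u=e-(1-\psi)h$, which gives (a). Condition (b) holds because both sides vanish. By (3), $u=O(\varepsilon\rho)=O(\delta/\kappa)$.

For a function $g$ with bounded support, splitting the singular integral at radius $\eta$ gives
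$$\|\nabla C_ig\|_{C^0}=O\big(\|g\|_{C^0}\log(1/\eta)+\eta\|\nabla g\|_{C^0}\big).$$
Apply this to $\chi_i\psi h$ and its derivatives. For $m=1,2,3$ we get
$$\nabla^mu=O(\varepsilon\eta^{1-m}\log k)=O(\kappa^{-1}\eta^{2-m}\log k),$$
which proves (c).

In a family, trivialize the surfaces $R_t$ near $t_0$. The coordinates and frames can be chosen smoothly in $t$. Since $B_t$ is upper semicontinuous, the cut-off functions chosen at $t_0$ still work for nearby $t$. This gives corrections locally in $t$, and we patch them with a partition of unity in $t$. $\square$

**3.B. Positivity of the double points.** Let $u$ be a correction and $\varphi=[s+u]:R\to\mathbf{CP}^2$. Denote by $\tau(p)$ the oriented tangent plane of $\varphi$ at $p$.

Outside $\Delta(1/2)$, (G3) and (c) show that $\varphi$ is an immersion and that
$$\mathrm{dist}(\tau(p),\gamma(p))=o(\eta).\tag{4}$$

On $\Delta(3/4)$ we have $u=O_\infty(\delta)$ by the Cauchy estimates. Let $z$ be a holomorphic coordinate centred at a cusp. By (b), the derivatives of $\varphi$ and of $f|_R$ both vanish at $z=0$, so their quotients by $z$ differ by $O_\infty(\delta)$. Thus $\varphi$ has an ordinary cusp, $\tau$ extends smoothly across it, and
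$$\tau=\gamma+O_\infty(\delta)\quad\text{on }\Delta(3/4).\tag{5}$$
In particular (4) holds everywhere, and all the planes $\tau(p)$ are symplectic.

The map $\varphi$ is injective on discs of a uniform radius. This is clear away from the cusps. At a cusp we can write $\varphi=(z^2,g(z))$ with uniform bounds, $g'(0)=0$ and $|g'''(0)|\ge c$, so that $g(z)\ne g(-z)$ for small $z\neq0$.

**Proposition.** *Let $\varphi(p)=\varphi(p')$ with $p\ne p'$. Then either $p$ and $p'$ both belong to $B$, and $\varphi$ is holomorphic near both, or a linear map $\mathrm{Id}+o(1)$ sends $\tau(p)$ and $\tau(p')$ to two distinct complex lines. In particular every transverse double point is positive.*

**Proof.** By local injectivity, $\mathrm{dist}(p,p')\ge c>1/\kappa$. Write $\gamma(p)=(f(p),\ell)$. We have $\ell s(p)=0$ and $\nabla(\ell s)(p)=O(\varepsilon)$, so $p$ is 1-tangent to $\gamma(p)$. By (c), $\mathrm{dist}(f(p),f(p'))=o(\delta)$, hence $\ell s(p')=o(\delta)$. Moreover
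$$\nabla(\ell s)(p')=O\big(\varepsilon+\mathrm{dist}(\gamma(p),\gamma(p'))\big).$$
So there is $c_0>0$ such that $p$ and $p'$ are 1-partners whenever $\mathrm{dist}(\gamma(p),\gamma(p'))\le c_0\eta$. This is the first case.

Otherwise, by (4), the planes $\tau(p)$ and $\tau(p')$ are $o(\eta)$-close to two complex lines which make an angle $\ge c\eta$. This is the second case. $\square$

**3.C. General position.** Call a correction *general* if $\varphi$ has no triple point, no cusp has the same image as another point, and $\tau(p)\ne\tau(p')$ at each double point. By 3.B, $\varphi(R)$ is then a positive cuspidal curve.

**Proposition.** *General corrections exist. Given a smooth path of sparse sections and general corrections at its ends, these are joined, after reparametrizing the path, by a smooth family of general corrections.*

**Proof.** The corrections form an open subset of an affine space. Its direction $V$ consists of the sections which satisfy (b) and are holomorphic near $S=(B\cap R)\cup\Delta$.

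By sparseness, each component of $R$ contains a point outside $S$. Take meromorphic sections with poles of high order at these points, and cut them off near the poles. By Riemann–Roch we obtain elements of $V$ with arbitrary holomorphic 2-jets, subject to (b), at any finite subset of $S$. At points outside $S$ we can prescribe values with bump functions.

Now vary $u$ by a small $v\in V$, and consider the three maps
$$(\tau(p),\tau(p'))\in E^2,\qquad(\varphi(p),\varphi(p'),\varphi(p''))\in(\mathbf{CP}^2)^3,\qquad(\varphi(q),\varphi(p))\in(\mathbf{CP}^2)^2.$$
In the first, $p$ and $p'$ lie in a small neighbourhood of $B\cap R$. In the third, $q$ is a cusp. By local injectivity we need only consider points at mutual distances $\ge1/\kappa$. By compactness, all three maps are submersions with respect to $v$ in a suitable finite-dimensional subspace of $V$.

The diagonals have real codimensions $6,8,4$, while the points vary in dimensions $4,6,2$. By Sard's theorem, almost every small $v$ avoids the diagonals.

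The count leaves room for one more parameter. In a family, the meromorphic sections above extend smoothly to nearby $t$, since the relevant $H^1$ vanishes, and can be cut off in $t$. So the same argument makes any path of corrections general by an arbitrarily small perturbation. By 3.A and convexity there is a path joining the two given corrections. Since generality is open, the perturbed ends are joined to the given ones by segments of general corrections. $\square$

## 4. Proof of Theorem 1

**4.A. Extension to $X$.** We now extend $\varphi$ to $X$. As in [Au1], the normal derivative must be adjusted so that the rank drops exactly along $R$.

**Proposition.** *To each correction one can associate a map $\tilde f:X\to\mathbf{CP}^2$, smoothly in families, such that:*

*(i) $\tilde f|_R=\varphi$, and $\mathrm{Im}\,d\tilde f_p=\tau(p)$ for $p\in R$;*

*(ii) the $C^2$ distance from $\tilde f$ to $f$ is $o(1)$;*

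*(iii) the real Jacobian of $\tilde f$ is at least $c\min(1,\mathrm{dist}(\cdot,R))^2$.*

*If $I$ is integrable, $s$ is holomorphic and $u=0$, then $\tilde f=f$.*

**Proof.** Write points near $R$ as $\exp_pv$ with $v$ normal to $R$, and trivialize $L^k$ by parallel transport along normal geodesics. We take $\tilde f=[s+U]$, where
$$U(p,v)=\chi(|v|/r)\,u(p)+\chi(|v|/\eta)\,b_p(v).$$
To define the real linear map $b_p$, first take $b=0$ and let $n_p(v)$ be the component of $d\tilde f_p(v)$ orthogonal to $\tau(p)$. Then let $b_p(v)$ be the vector orthogonal to $(s+u)(p)$ which projects to $-n_p(v)$. With this choice, $\mathrm{Im}\,d\tilde f_p\subset\tau(p)$.

Outside $\Delta(1/2)$, $b$ is a function of $(p,u,\nabla u)$ with bounded derivatives, and it is $O_\infty(\varepsilon)$ when $u=0$. On $\Delta(3/4)$ it is $O_\infty(\delta)$, by (5). So (c) gives $\nabla^mb=o(\eta^{1-m})$ for $m=0,1,2$. Hence $\|U\|_{C^2}=o(1)$. This proves (ii), and also (i), since $|\partial f|\ge c$. The last assertion of the proposition is clear.

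Suppose (iii) fails along points $x_k\notin R$, and pass to a holomorphic limit $F=(F_1,F_2)$ centred at $x_k$. By (ii), $\tilde f\to F$ in $C^2_{loc}$. Necessarily $\det dF(0)=0$, so $d_k=\mathrm{dist}(x_k,R)\to0$. We may assume $\partial_1F_1(0)\ne0$.

Write $d\tilde f$ in real $2\times2$ blocks $A_{ij}$, and put $\Sigma=A_{22}-A_{21}A_{11}^{-1}A_{12}$. The Jacobian is $\det A_{11}\det\Sigma$. By (i), $\Sigma$ vanishes on $R$. It converges in $C^1$ to multiplication by the holomorphic function $g=\det dF/\partial_1F_1$, which vanishes transversally. So $\Sigma(x_k)/d_k$ subconverges to multiplication by $dg_0(v)\neq0$, where $v$ is a unit normal to $\{g=0\}$. The Jacobian divided by $d_k^2$ thus has a positive limit, a contradiction. $\square$

Take $u$ general and put $D=\varphi(R)$. By (iii), $\tilde f$ is a covering over $\mathbf{CP}^2\setminus D$; let $\theta$ be its monodromy. By (ii), $\tilde f^*\mathcal O(1)\simeq L^k$. Since $d\tilde f=\partial f+o(1)$ and $|\partial f|\ge c$, we also have
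$$\tilde f^*\omega_0\wedge\omega>0\quad\text{everywhere.}\tag{6}$$

In the rest of this section $k$ is fixed and constants may depend on it. We shall modify $\tilde f$ in an arbitrarily thin neighbourhood of $R$, by an arbitrarily $C^1$-small amount, keeping its critical set and its 1-jet along $R$. This preserves $D$, $\theta$ and (6).

**4.B. The model at a cusp.** Use a holomorphic coordinate $z$ on $R$ centred at the cusp, and an affine chart of $\mathbf{CP}^2$. Then $\varphi'(z)=z\,a(z)$, where $a$ is holomorphic, spans $\tau$, and satisfies $\det(a,a')(0)\ne0$. Near the cusp, $d\tilde f$ maps the normal plane of $R$ isomorphically onto $\tau$. So there are smooth coordinates $(z,v)\in\mathbf C^2$ in which
$$\tilde f=\varphi(z)+v\,a(z)+Q(z,v),\qquad Q=O(|v|^2).$$

For small $\nu>0$, multiply $Q$ by $1-\chi(|z|/\nu)\chi(|v|/\nu^2)$. In the region $|z|\le2\nu$, $|v|\le2\nu^2$, both the old and the new $Q$ satisfy $d_vQ=O(|v|)$ and $d_zQ=O(\nu|v|)$. Hence, for $\xi\in\mathbf C$ of modulus 1,
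$$d\tilde f(0,\xi)=\xi a+O(|v|),\qquad d\tilde f(\xi,-z\xi)=\xi v\,a'+O(\nu|v|).$$
So the new Jacobian has the same sign as the old one, and is still $\ge c|v|^2$.

Near the origin the map is now $\varphi(z)+va(z)$. It is holomorphic, with complex Jacobian $v\det(a',a)$, and $\varphi'$ has a simple zero. By Whitney's criterion it is equivalent to $(x,y^3-xy)$.

**4.C. The structure $J$.** Near the cusps of $D$ put $J=J_0$. At a node, 3.B provides a tame linear complex structure for which both tangent planes are complex. Choose a chart whose differential at the node is complex linear for this structure, and in which the branches are the axes. This defines $J$ near the node.

The tame linear structures for which a given symplectic plane is a complex line form a contractible set. So we can extend $J$ to $T\mathbf{CP}^2|_D$, keeping $\tau$ complex. This gives $R$ a complex structure, unchanged near the cusps, and makes $N=\varphi^*T\mathbf{CP}^2/\tau$ a complex line bundle.

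Let $R^\circ$ be $R$ minus the cusps. Choose a holomorphic structure on $N|_{R^\circ}$, and a local diffeomorphism $\Psi$ from a neighbourhood of its zero section to $\mathbf{CP}^2$, such that:

- $\Psi$ extends $\varphi$, and along the zero section $d\Psi$ is complex linear and induces the identity of $N$;
- $\Psi$ is holomorphic over punctured neighbourhoods of the cusps and over neighbourhoods of the preimages of the nodes.

Such choices exist locally. They can be patched, since $\bar\partial$-operators and the admissible 1-jets of $\Psi$ form affine spaces.

On a thin enough tube, the complex structure pushed forward by $\Psi$ agrees with the one already defined near the singular points. We obtain an integrable tame $J$ near $D$, for which $D$ is a complex curve. After shrinking the neighbourhood, we extend it to a tame structure on $\mathbf{CP}^2$.

**4.D. The model along the fold.** Over $R^\circ$, the bundle $W=\ker d\tilde f$ is a complement to $TR$, and we orient it accordingly. Near $R^\circ$ write $\tilde f=\Psi\circ G$. The composite of $G$ with the projection $N\to R^\circ$ is a retraction whose fibres are tangent to $W$. We can therefore identify a neighbourhood of $R^\circ$ with a neighbourhood of the zero section of $W$ so that $G$ preserves fibres. Then
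$$G(v)=G_2(v)+O(|v|^3),$$
where $G_2:W\to N$ is quadratic. Near the cusps $G$ is holomorphic, and by extracting a square root in each fibre we choose the identification so that $G=G_2$ there.

By 4.A(iii) and 4.B, the Jacobian of $G_2$ is a positive definite quadratic form on $W$. It defines a complex structure on $W$. Two binary quadratic forms are trace-free with respect to their Jacobian, so
$$G_2(v)=A(v\otimes v)$$
for an orientation-preserving real linear isomorphism $A:W\otimes_{\mathbf C}W\to N$. Near the cusps $A$ is complex linear. The maps $A_\lambda=A^{1,0}+\lambda A^{0,1}$, $0\le\lambda\le1$, all preserve the orientation.

We make two changes, both over a compact part of $R^\circ$. First multiply the cubic remainder by $1-\chi(|v|/\nu)$, with $\nu$ small. This changes the fibre derivative by $O(|v|^2)$, whereas its singular values are $\ge c|v|$. Then replace $A$ by $A_{\lambda(|v|)}$, where $\lambda=0$ near $0$, $\lambda=1$ on $[\nu,\infty)$, and $\sup_x|x\lambda'(x)|$ is small. A logarithmic cut-off has these properties. Neither change creates a critical point.

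Near $R^\circ$ we now have $G(v)=A^{1,0}(v\otimes v)$. This is a holomorphic fold, for the holomorphic structure on $W$ whose square is that of $N$. Together with 4.B, this shows that $J_X=\tilde f^*J$ extends smoothly across $R$, and that $\tilde f$ has the local models of Theorem 1.

**4.E. Tameness.** We conclude with the usual argument for branched coverings (cf. [Au1]). We have $\tilde f^*\omega_0(\xi,J_X\xi)>0$ unless $\xi\in\ker d\tilde f$. The nonzero kernels are $J_X$-complex lines, and (6) says that $\omega$ is positive on them. By compactness,
$$\Omega_\lambda=(1-\lambda)k^{-1}\tilde f^*\omega_0+\lambda\omega$$
tames $J_X$ for small $\lambda>0$.

By (6) and $(\tilde f^*\omega_0)^2\ge0$, all the forms $\Omega_\lambda$ with $0<\lambda\le1$ are symplectic. They are cohomologous to $\omega$. Moser's theorem gives a diffeomorphism $\phi$, isotopic to the identity, with $\phi^*\Omega_\lambda=\omega$. The map $\tilde f\circ\phi$ and the structures $\phi^*J_X$ and $J$ satisfy Theorem 1. $\square$

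## 5. Proof of Theorem 2

**5.A. Definition of the invariant.** We call *data* the choices made in section 1: an atlas, a generic sequence, the radius $r$, and the weighted centres with their unitary frames.

Call a segment $[w,w']$ *sparse* if $s^{w''}$ is sparse for every $w''$ on it. If $w$ and $w'$ are independent, then $(1-\lambda)w+\lambda w'$ gives a random section of the type considered in 1.D: each centre is taken twice, with weights $(1-\lambda)\mu_i$ and $\lambda\mu_i$. Apply Proposition 2.A for $\lambda=0,\frac1k,\dots,1$, and use the remark preceding it. We find that $[w,w']$ is sparse with probability $1-O(k^{-4})$.

Call $w$ *central* if $s^w$ is 2-sparse and $[w,w']$ is sparse for a set of $w'$ of measure $>1/2$. By Fubini's theorem, $w$ is central with probability $1-O(k^{-4})$. Any two central points are joined by two consecutive sparse segments.

We define $(D_k,\theta_k)$ to be the pair given by 4.A for any data, any central $w$, and any general correction of $s^w$.

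**5.B. Independence of the choices.** Two sets of data are joined by a smooth family of data with uniform constants. Indeed, we first decrease both radii to a common small value. We take the union of the two systems of centres and vary the weights; adding centres of weight zero does not affect centrality. For the generic sequences we use Auroux's theorem, and for the atlases, convexity.

Fix $k$ large. By uniform continuity, there is a subdivision $0=t_0<\dots<t_m=1$ with the following property: for every $w$, if $s_{t_i}^w$ is 2-sparse, then $s_t^w$ is sparse for all $t\in[t_i,t_{i+1}]$. No bound on $m$ is needed.

Choose $w_i$ central at both times $t_i$ and $t_{i+1}$, and use it on that interval. At time $t_i$, join $w_{i-1}$ to $w_i$ by two sparse segments. Do the same at times $0$ and $1$ with the given central coefficients. After reparametrization we obtain a smooth path of sparse sections between the two given ones.

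By 3.C, the two branch curves are joined by an isotopy of positive cuspidal curves $D_t$. By 4.A, the maps $\tilde f_t$ form a covering of the complement of $\bigcup_t\{t\}\times D_t$ in $[0,1]\times\mathbf{CP}^2$. So the isotopy carries one monodromy to the other.

It remains to change the connection on $L$. Two connections of curvature $-i\omega$ differ by a closed 1-form. With the appropriate sign, the time-one flow of its $\omega$-dual vector field is a symplectomorphism which pulls back one connection to a gauge transform of the other. Transporting the data by this map does not change $(D_k,\theta_k)$. This proves the first assertion of Theorem 2.

**5.C. Projective surfaces.** Take a holomorphic atlas. There is a generic sequence of holomorphic sections (cf. [D], [ADKY, §4]); we recall why. In the rescaled metric, the Kodaira Laplacian $\Box$ on $L^k$-valued $(0,1)$-forms is $\ge c$. Hence its inverse is uniformly bounded on $L^2$ with weight $e^{-a\,\mathrm{dist}(x,\cdot)}$, for a small $a>0$ and any $x$. Volume growth is uniformly polynomial, so elliptic estimates give $\bar\partial^*\Box^{-1}\bar\partial s=O_\infty(\varepsilon)$ for any generic $s$. Subtracting this term makes $s$ holomorphic without changing its limits.

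With these data, the structures are not modified in 1.C, and $H$ fixes holomorphic sections. Moreover $\bar\partial e_{i,a}=O_\infty(k^{-\infty})$. So for central $w$ there is a holomorphic section $s'$ with $s'-s^w=O_\infty(k^{-\infty})$. After an arbitrarily small change, $[s']$ is a generic projection. Its branch curve has only ordinary nodes and cusps, and is normalized by the ramification curve [CF].

The sections on the segment from $s^w$ to $s'$ are generic, sparse, and holomorphic near their cusps. Thus section 3 and 4.A apply to this path. At $s'$, the zero section is a general correction, and the associated map is $[s']$ itself. This completes the proof of Theorem 2. $\square$

## 6. Some consequences

**6.A. Nets and dual curves.** Let $f$ be as in Theorem 1. The $J$-lines form a plane $V^*$ [G], which carries the dual elliptic structure of [S], [McK]. Their preimages under $f$ form a net of $J_X$-curves, Poincaré dual to $kc_1(L)$. By the local models, $f$ is transverse to a $J$-line unless that line is tangent to a branch of $D_k$. So the discriminant of the net is the dual curve $D_k^*\subset V^*$. The duality theorem and the Plücker formulas of [S] therefore apply to every integral symplectic 4-manifold.

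**6.B. Braid monodromy.** A generic pencil of $J$-lines associates to $D_k$ a factorization of the full twist into half-twists, squares of half-twists and cubes of half-twists. Up to Hurwitz moves and conjugation, it depends only on the symplectic isotopy class of the curve [KK, §4]. Hence:

**Corollary.** *For large $k$, this positive factorization and the group $\pi_1(\mathbf{CP}^2\setminus D_k)$ are invariants of $(X,\omega,L)$. In particular, the braid monodromy type and the fundamental group of the complement, for the branch curve of a generic projection of high degree, are symplectic invariants of a polarized surface.*

Previously this was known up to pairs of opposite nodes for the factorization [AK], and for a quotient of the group [ADKY].

**6.C. Isotopic algebraic curves.** A version of the next statement for smooth isotopy appears in [C1, Corollary 4.1].

**Corollary.** *There exist algebraic plane curves with ordinary nodes and cusps which are isotopic through positive cuspidal curves, but not through algebraic ones.*

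**Proof.** Manetti [Ma] constructed surfaces $S,S'$ with ample canonical bundles which are not deformation equivalent. Catanese [C2] proved that they are symplectomorphic for Kähler forms in their canonical classes. A symplectomorphism preserves the canonical bundle as a complex line bundle. So by Theorem 2, the branch curves $D,D'$ of generic $k$-canonical projections are isotopic for large $k$.

An equisingular path of algebraic curves from $D$ to $D'$ would deform $S$ to a generic covering branched along $D'$. A generic covering of degree at least 12 is determined by its branch curve [K1], [N]. This covering would therefore be $S'$, a contradiction. $\square$
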